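\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\def\F{\mathcal{F}}
\def\P{\mathcal{P}}
\def\Q{\mathcal{Q}}
\def\I{\mathcal{I}}
\def\J{\mathcal{J}}
\def\se{\subseteq}

\title{Counting ordered $r$-graphs:\\ the jump from exponential to factorial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many $r$-uniform hypergraphs ($r$-graphs) on $n$ vertices avoid a given family of induced configurations? We allow configurations to be forbidden in a prescribed vertex order. This setting contains both the usual unordered problem and the Stanley--Wilf problem on permutations. Balogh, Bollob\'as and Morris conjectured in 2006 that the answer jumps from exponential to factorial. For graphs, this was proved by Bonnet, Giocanti, Ossona de Mendez, Simon, Thomass\'e and Toru\'nczyk.

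Here, we prove the jump in every uniformity: for every forbidden family, the number of $r$-graphs is either $2^{O(n)}$ or at least $\lfloor n/r\rfloor!$ for all $n$. The second bound is best possible up to a factor $2^{o(n)}$, and there is no jump if the edge sizes are unbounded. More generally, our result holds for all ordered structures in a finite relational language. We also show that there are only finitely many minimal obstructions to exponential growth, and that for a finite forbidden family it is decidable which case occurs. The main tool is a procedure that reconstructs an $r$-graph from half of its vertices and $O(n)$ further bits.
\end{abstract}

\section{Introduction}

\subsection{History}

For a family $\F$ of $r$-uniform hypergraphs ($r$-graphs), let $f(n,\F)$ be the number of $r$-graphs on $[n]:=\{1,\dots,n\}$ with no induced copy of a member of $\F$. The basic questions about this function are which orders of growth it can have, and how to tell them apart by looking at $\F$.

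The subject began with the enumeration of $K_s$-free graphs by Erd\H{o}s, Kleitman and Rothschild~\cite{EKR}. For graphs, Pr\"omel and Steger~\cite{PS}, Alekseev~\cite{Al}, and Bollob\'as and Thomason~\cite{BT} determined $\log f(n,\F)$ up to $o(n^2)$. Dotson and Nagle~\cite{DN} gave an analogue for $r$-graphs. Alon, Balogh, Bollob\'as and Morris~\cite{ABBM} for $r=2$, and Terry~\cite{Te} in general, showed that $f(n,\F)$ is either $2^{\Theta(n^r)}$ or at most $2^{O(n^{r-\varepsilon})}$. Much less is known in the second case. Balogh, Clemen and Mattos~\cite{BCM} treated all families of $3$-graphs on four vertices, and found that $f(n,\F)$ is then bounded, linear, or one of
\[
2^{\Theta(n\log n)},\qquad 2^{\Theta(n^2)},\qquad 2^{\Theta(n^2\log n)},\qquad 2^{\Theta(n^3)}.
\]
A gap below $2^{\Theta(n\log n)}$ exists for every $\F$: the function $f(n,\F)$ is either $2^{O(n)}$ or $n^{\Omega(n)}$, see~\cite{BBW,LT,SZ}. This jump is caused by relabelling, since a single $r$-graph with few symmetries already has factorially many copies on $[n]$.

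The problem becomes much richer when relabelling is not free. An \emph{ordered $r$-graph} is an $r$-graph with a linear order on its vertices, and copies of it have to respect this order. We define $f(n,\F)$ for families of ordered $r$-graphs as before, using the natural order of $[n]$. The unordered problem is the special case in which $\F$ is closed under reordering. A class $\P$ which is closed under isomorphism and under taking induced substructures is a \emph{hereditary property}. Its \emph{speed} is the size of the set $\P_n$ of its members on $[n]$.

Already for $r=2$, the ordered problem contains the Stanley--Wilf conjecture, which says that only $2^{O(n)}$ permutations of $[n]$ avoid a fixed pattern. This was proved by Marcus and Tardos~\cite{MT}, using a reduction of Klazar~\cite{Kl}. Klazar and Marcus~\cite{KM}, and independently Balogh, Bollob\'as and Morris~\cite{BBM}, extended the method to properties of ordered hypergraphs which are also closed under deleting and shrinking edges. The latter authors proposed that these extra closure assumptions are not needed.

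\begin{conjecture}[Balogh, Bollob\'as and Morris~\cite{BBM}]\label{conj}
The speed of a hereditary property of ordered graphs, or more generally of ordered hypergraphs,\footnote{In~\cite{BBM}, edges may have any size at least two, and restricting to a set $X$ replaces each edge by its intersection with $X$. A hereditary property of ordered $r$-graphs becomes hereditary in this sense, with the same speed, when all sets of size $2,\dots,r-1$ are added as edges.} is either $2^{O(n)}$ or at least $n^{n/2+o(n)}$.
\end{conjecture}

The case of graphs was settled by Bonnet, Giocanti, Ossona de Mendez, Simon, Thomass\'e and Toru\'nczyk~\cite{TW}, see also~\cite{ST}. They showed that exponential speed is equivalent to bounded twin-width, and to the model-theoretic condition of being monadically NIP. Their enumeration applies to binary relations. For relations of any arity, Braunfeld and Laskowski~\cite{BL1,BL2} proved that properties which are not monadically NIP have superexponential speed. Han\v{c}l and Klazar~\cite{HK} established two jumps for ordered hypergraphs at lower speeds. As far as we know, the existence of a jump from exponential to factorial speed was open for every $r\ge3$.

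\subsection{Our results}

Our first theorem establishes the jump in every uniformity.

\begin{theorem}\label{thm:jump}
Let $r\ge2$ and let $\F$ be any family of ordered $r$-graphs. Then either $f(n,\F)\le 2^{O(n)}$, or
\[
f(n,\F)\ge\lfloor n/r\rfloor!\qquad\text{for every }n.
\]
\end{theorem}

We will see that the second bound is sharp up to a factor $2^{o(n)}$, and that no jump exists without a bound on the size of the edges. Thus the jump predicted by Conjecture~\ref{conj} does occur for $r$-graphs, but it ends at $n^{n/r+o(n)}$ instead of $n^{n/2+o(n)}$.

More generally, we determine which side of the jump a property lies on, and we allow several relations at once. Fix $r,q\ge2$. A \emph{coloring} is a pair $H=(V,\chi)$, where $V$ is a finite linearly ordered set and $\chi:V^r\to[q]$. For a suitable $q$, colorings encode the ordered structures in any finite language of relations of arity at most $r$. Ordered $r$-graphs need only $q=2$.

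To state the next theorem, we need some definitions. The \emph{order type} of a tuple records, for every two entries, whether the first is smaller than, equal to, or larger than the second. For $K\ge r$, a \emph{$K$-frame} in $H$ is a family of vertices $v^k_c$, where $k\in[r]$ and $c\in[K]$, not necessarily distinct, such that
\[
\theta(c_1,\dots,c_r):=\chi(v^1_{c_1},\dots,v^r_{c_r})
\]
depends only on the order type of $(c_1,\dots,c_r)$. We may therefore regard $\theta$ as a function on $\mathbb Z^r$. A set $U\se[r]$ \emph{splits} the frame if $\theta$ depends only on the order type of $(c_k)_{k\in U}$ and the order type of $(c_k)_{k\notin U}$. Distinct $i,j\in[r]$ are \emph{tied} if no splitting set contains exactly one of them. For example, an induced matching with $K$ edges in an $r$-graph gives a frame in which all pairs are tied.

Two sets $I,J\se V$ are \emph{$K$-linked} if some $K$-frame has a tied pair $i,j$ with $v^i_c\in I$ and $v^j_c\in J$ for all $c\in[K]$. A \emph{$K$-grid} consists of disjoint intervals $I_1<\dots<I_K$ and disjoint intervals $J_1<\dots<J_K$ of $V$ such that $I_a$ and $J_b$ are $K$-linked for all $a,b\in[K]$.

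\begin{theorem}\label{thm:class}
For all $r,q\ge2$ there are finitely many hereditary properties $\Q^1,\dots,\Q^s$ such that the following are equivalent for every hereditary property $\P$ of colorings.
\begin{enumerate}
\item[$(a)$] $|\P_n|\le2^{O(n)}$.
\item[$(b)$] $|\P_n|<\lfloor n/r\rfloor!$ for some $n$.
\item[$(c)$] $\P$ contains none of $\Q^1,\dots,\Q^s$.
\item[$(d)$] For some $K\ge r$, no member of $\P$ has a $K$-grid.
\end{enumerate}
Moreover, if $\P$ is given by a finite list of forbidden induced colorings, then it is decidable whether these conditions hold.
\end{theorem}

The model-theoretic characterization of~\cite{TW} also extends to every arity. Following~\cite{BL2}, we call $\P$ \emph{monadically NIP} if no expansion by unary predicates of a model of the first-order theory of $\P$ has the independence property.

\begin{corollary}\label{cor:nip}
A hereditary property of ordered structures in a finite relational language has speed $2^{O(n)}$ if and only if it is monadically NIP.
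\end{corollary}

The main part of the work is the following upper bound.

\begin{theorem}\label{thm:upper}
For all $r,q\ge2$ and $K\ge r$ there is a constant $C$ such that at most $C^n$ colorings on $[n]$ have no $K$-grid.
\end{theorem}

To prove it, we cut $[n]$ into short intervals. A version of the Marcus--Tardos theorem shows that each interval interacts in a complicated way with only boundedly many others. We then show that in every $r$-tuple, some of the entries can be replaced by representatives without changing the color. The representatives occupy at most half of the vertices, and the replacement rules take $O(n)$ bits to describe. Apart from Corollary~\ref{cor:nip}, our proofs use nothing beyond Ramsey's theorem and its product version.

Section~\ref{sec:sharp} contains the examples showing that Theorem~\ref{thm:jump} is sharp. We prove Theorem~\ref{thm:upper} in Section~\ref{sec:upper}, and the remaining results in Section~\ref{sec:lower}.

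\section{Sharpness discussion of Theorem~\ref{thm:jump}}\label{sec:sharp}

We give two examples. The first shows that $\lfloor n/r\rfloor!$ is the right threshold. For a permutation $\pi\in S_m$, let $G^r_\pi$ be the ordered $r$-graph on $[rm]$ with the $m$ edges
\[
\big\{(r-1)(a-1)+1,\dots,(r-1)a\big\}\cup\big\{(r-1)m+\pi(a)\big\},\qquad a\in[m].
\]

\begin{lemma}\label{lem:sharp1}
Let $\P$ consist of the induced subgraphs of the $r$-graphs $G^r_\pi$, over all permutations $\pi$. Then $|\P_{rm}|\ge m!$ for all $m$, and $|\P_n|\le\lfloor n/r\rfloor!\cdot2^{o(n)}$.
\end{lemma}

\begin{proof}
The first bound holds because $G^r_\pi$ determines $\pi$. A member of $\P_n$ with $k$ edges is determined by its $rk$ non-isolated vertices and a permutation of $[k]$. Hence, with $m=\lfloor n/r\rfloor$,
\[
|\P_n|\le\sum_{k=0}^m\binom n{rk}k!\le m!\sum_{k=0}^m\binom{n}{rk}\frac1{(m-k)!}.
\]
If $m-k\ge n/\sqrt{\log n}$ and $n$ is large, then $(m-k)!\ge2^n$. For all other $k$, we have $\binom n{rk}=2^{o(n)}$.
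\end{proof}

The second example shows that the uniformity has to be bounded.

\begin{lemma}\label{lem:sharp2}
For every function $\omega(n)\to\infty$ there is a hereditary property of ordered hypergraphs whose speed is not $2^{O(n)}$, but is at most $\omega(n)^n$ for all large $n$.
\end{lemma}

\begin{proof}
Take integers $2\le r_1<r_2<\cdots$ and put $m_t=3t^{r_t}$. Let $\P$ consist of the induced subgraphs of all $G^{r_t}_\pi$ with $t\ge1$ and $\pi\in S_{m_t}$. For $n=r_tm_t$ we have $|\P_n|\ge m_t!\ge(m_t/3)^{m_t}=t^n$.

Now let $n$ be arbitrary. An edge of size $r_t$ can occur only if $r_t\le n$. A member of $\P_n$ with such an edge has at most $\min\{m_t,n/r_t\}$ edges. As in Lemma~\ref{lem:sharp1}, there are at most $2^nm_t^{n/r_t}\le(4t)^n$ of these members. Thus $|\P_n|\le1+\tau(4\tau)^n$, where $\tau=\max\{t:r_t\le n\}$. It remains to let $r_t$ grow fast enough.
\end{proof}

Adding all smaller sets as edges, as in the footnote to Conjecture~\ref{conj}, gives the same conclusions under the convention of~\cite{BBM}.

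\section{Proof of Theorem~\ref{thm:upper}}\label{sec:upper}

Fix $r,q\ge2$ and $K\ge r$. All constants in this section depend only on these numbers. We write \emph{linked} for $K$-linked, and call a coloring \emph{grid-free} if it has no $K$-grid. Being linked is symmetric, and is preserved when either set is enlarged. In particular, being grid-free is a hereditary property. If $[r]=U\cup W$ is a partition, $x\in V^U$ and $y\in V^W$, then $\chi(x,y)$ denotes the color of the $r$-tuple formed by $x$ and $y$.

We start by showing that sets which are not linked interact in a bounded way.

\begin{lemma}\label{lem:rows}
There is a constant $T$ with the following property. Let $(V,\chi)$ be a coloring, let $X_1,\dots,X_r\se V$, and let $[r]=U\cup W$ be a partition. Suppose that $X_i$ and $X_j$ are not linked whenever $i\in U$ and $j\in W$. Then the matrix $\big(\chi(x,y)\big)$, where $x\in\prod_{i\in U}X_i$ and $y\in\prod_{j\in W}X_j$, has at most $T$ distinct rows.
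\end{lemma}

\begin{proof}
We first observe that the splitting sets of a frame form a Boolean algebra. They are clearly closed under complementation. Suppose that $A$ and $B$ split, and let $c\in\mathbb Z^r$. Add a large integer to the entries of $c$ outside $A$, and then a much larger integer to the entries outside $B$. Neither step changes $\theta$. The order type of the resulting tuple is determined by the order types of $c$ on $A\cap B$, $A\setminus B$, $B\setminus A$ and $[r]\setminus(A\cup B)$. Hence $A\cap B$ splits. Two indices are tied exactly when they lie in the same atom of this algebra. Consequently, if $U$ does not split, then some $i\in U$ is tied to some $j\in W$.

Let $N$ be a large constant, put $T=q^N$, and suppose that $R_1$ is a set of $T$ tuples $x$ with pairwise distinct rows. For $c=1,\dots,N$, choose a column $y_c$ which is not constant on $R_c$. Let $R_{c+1}\se R_c$ be a largest set on which this column is constant, and choose $x_c\in R_c\setminus R_{c+1}$. This is possible because $|R_c|\ge q^{N-c+1}\ge2$. We obtain
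\begin{equation}\label{eq:differ}
\chi(x_c,y_c)\ne\chi(x_{c'},y_c)\qquad\text{for all }c<c'.
\end{equation}

Let $(v^1_c,\dots,v^r_c)$ be the tuple formed by $x_c$ and $y_c$. Label each set $\{c_1<\dots<c_r\}\se[N]$ by the function
\[
[r]^r\to[q],\qquad(e_1,\dots,e_r)\mapsto\chi\big(v^1_{c_{e_1}},\dots,v^r_{c_{e_r}}\big).
\]
By Ramsey's theorem, some $K+r$ indices have the same label on all their $r$-subsets. The first $K$ of these indices form a $K$-frame, since any smaller set of them can be completed to an $r$-set using the last $r$. By~\eqref{eq:differ}, the set $U$ does not split this frame. So some $X_i$ with $i\in U$ is linked to some $X_j$ with $j\in W$, a contradiction.
\end{proof}

From now on, $\Pi$ denotes a partition of $V$ into intervals, called \emph{parts}. A \emph{$\Pi$-interval} is a union of consecutive parts. For an interval $I$, let $\nu_\Pi(I)$ be the maximum number of pairwise disjoint $\Pi$-intervals linked to $I$. A set $S$ of parts is a \emph{transversal for $I$} if every $\Pi$-interval linked to $I$ contains a member of $S$. Recall that a finite family of intervals with no $k+1$ disjoint members can be pierced by $k$ points. Hence $I$ has a transversal of size $\nu_\Pi(I)$.

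The next lemma says that $\nu_\Pi$ is bounded on average. It can be deduced from Geneson's theorem on double permutation matrices~\cite{Ge}. We include a proof, which follows the method of Marcus and Tardos~\cite{MT}.

\begin{lemma}\label{lem:MT}
There is an integer constant $D$ with the following property. If $H$ is grid-free, $\Pi$ has at most $m$ parts, and $\I$ is a family of at most $m$ disjoint intervals, then
\[
\sum_{I\in\I}\nu_\Pi(I)\le Dm.
\]
\end{lemma}

\begin{proof}
Let $g(m)$ be the maximum possible value of the sum. Put $\ell=K^2$ and $A=\ell^2K(2^\ell+4^\ell)$. We will prove that
\begin{equation}\label{eq:rec}
g(\ell m)\le(\ell-1)g(m)+Am.
\end{equation}
As $g(1)\le1$, this gives $g(\ell^t)\le A\ell^t$ for all $t$. Since $g$ is monotone, we may then take $D=A\ell$.

Suppose that $|\I|,|\Pi|\le\ell m$. Divide $\I$ into at most $m$ \emph{groups}, each consisting of at most $\ell$ consecutive members. In the same way, merge the parts of $\Pi$ into at most $m$ \emph{blocks}, which form a partition $\Pi'$. For each $I\in\I$, fix a family $\J(I)$ of $\nu_\Pi(I)$ disjoint $\Pi$-intervals linked to $I$. We count the pairs $(I,J)$ with $J\in\J(I)$.

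For each group we mark some blocks, in two steps. First, call a $\Pi'$-interval \emph{tall} if it is linked to at least $K$ members of the group. Among any $K2^\ell$ disjoint tall intervals, $K$ would be linked to the same members, giving a $K$-grid. So we can mark at most $K2^\ell$ blocks such that every tall interval contains a marked block. Second, we mark every block which contains $K$ members of $\J(I)$ for some $I$ in the group. There are at most $4^\ell$ families of disjoint $\Pi$-intervals inside a given block. Hence each block is marked in the second step for at most $K4^\ell$ groups, as otherwise we again find a $K$-grid.

For a given group and block, at most $\ell^2$ pairs $(I,J)$ have $I$ in the group and $J$ meeting the block. Therefore at most $Am$ pairs $(I,J)$ have $J$ meeting a block marked for the group of $I$.

To count the other pairs, fix a group and let $\widehat I$ be the smallest interval containing its members. Take a transversal for $\widehat I$ in $\Pi'$ of size $\nu_{\Pi'}(\widehat I)$. Let $(I,J)$ be one of the remaining pairs, with $I$ in this group. The union of the blocks meeting $J$ is linked to $\widehat I$. So $J$ meets a block $B$ of the transversal, and $B$ is unmarked. Moreover, $J$ lies in the maximal run of unmarked blocks containing $B$. This run is not tall, so for a given $B$ there are at most $K-1$ choices for $I$. For each of them, at most $K-1$ members of $\J(I)$ lie inside $B$, and at most two others meet $B$. The group thus contributes at most $(K^2-1)\nu_{\Pi'}(\widehat I)$ remaining pairs. Summing over the groups gives~\eqref{eq:rec}.
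\end{proof}

Listing a transversal for every part would cost about $m\log m$ bits, which is too much. We avoid the logarithm by refining the partition gradually, as in Klazar's argument~\cite{Kl}. In the next statement, the parts of $\Pi$ are identified with $1,\dots,m$ in their natural order.

\begin{lemma}\label{lem:cheap}
For every $m$ there is a family $\mathcal S_m$ of $2^{O(m)}$ maps from $[m]$ to subsets of $[m]$ with the following property. For every grid-free coloring and every $\Pi$ with $m$ parts, there is $S\in\mathcal S_m$ such that, for each part $I$, the set $S(I)$ is a transversal for $I$ of size at most $2\nu_\Pi(I)$.
\end{lemma}

\begin{proof}
Let $B_1<\dots<B_k$ be an inclusion-minimal transversal for $I$. Each $B_i$ lies in a $\Pi$-interval which is linked to $I$ and contains no other $B_j$. The intervals belonging to odd $i$ are pairwise disjoint, so $k\le2\nu_\Pi(I)$.

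Put $\Pi_0=\Pi$. Obtain $\Pi_{t+1}$ from $\Pi_t$ by merging the first part with the second, the third with the fourth, and so on, and stop when one part is left. We call a part of $\Pi_{t+1}$ the \emph{parent} of the one or two parts of $\Pi_t$ inside it, which are its \emph{children}. Note that $\sum_t|\Pi_t|=O(m)$.

We choose an inclusion-minimal transversal $S_t(I)\se\Pi_t$ for each $I\in\Pi_t$, starting from the last partition, where there are at most two possibilities. Let $I\in\Pi_t$ have parent $\widehat I$. If a $\Pi_t$-interval $J$ is linked to $I$, then the union of the parents of its parts is linked to $\widehat I$. Hence $J$ contains a child of a member of $S_{t+1}(\widehat I)$. These children therefore form a transversal for $I$, and we choose $S_t(I)$ among its subsets.

By Lemma~\ref{lem:MT} and the first paragraph, the sets $S_{t+1}(\widehat I)$ have total size at most $2D|\Pi_{t+1}|$. Given $S_{t+1}$, there are thus at most $2^{8D|\Pi_{t+1}|}$ possibilities for $S_t$, whatever the coloring. We let $\mathcal S_m$ be the set of all maps $S_0$ that can arise.
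\end{proof}

We also need a partition in which every part is short and has a small transversal. It is obtained by greedy merging, an idea used for permutations by Guillemot and Marx~\cite{GM} and for matrices in~\cite{TW}.

\begin{lemma}\label{lem:partition}
Let $H$ be a grid-free coloring on $[n]$ and let $L\ge1$. There is a partition $\Pi$ with at most $4n/L+2$ parts such that $|I|\le L$ and $\nu_\Pi(I)\le4D$ for all $I\in\Pi$.
\end{lemma}

\begin{proof}
A single vertex is not linked to any set. Indeed, suppose that $v^i_1=\dots=v^i_K$ in a frame. Replacing $c_i$ by $c_j$ for a fixed $j\ne i$ does not change $\theta$. So $\{i\}$ splits, and $i$ is tied to no index.

It follows that the partition into singletons satisfies both conditions on the parts. Among all partitions which satisfy them, let $\Pi$ have the least number $m$ of parts. Merging parts cannot increase $\nu_\Pi(I)$ for any fixed interval $I$. Hence the union $I$ of any two consecutive parts has $|I|>L$ or $\nu_\Pi(I)>4D$. Take $\lfloor m/2\rfloor$ disjoint such unions. At most $n/L$ are of the first kind, and by Lemma~\ref{lem:MT} at most $m/4$ are of the second. Thus $\lfloor m/2\rfloor\le n/L+m/4$, which gives the claim.
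\end{proof}

We now combine these lemmas. Let $h(n)$ be the number of grid-free colorings on $[n]$, with $h(0)=1$.

\begin{lemma}\label{lem:half}
There is a constant $C_0$ such that $h(n)\le C_0^{\,n}\max_{n'\le n/2}h(n')$ for all $n\ge1$.
\end{lemma}

\begin{proof}
Define the constants
\[
\Delta=(8D+1)^r,\qquad T'=\Delta^r\,T^{(\Delta+1)^r},\qquad E=r^22^rT',\qquad L=16E.
\]
By increasing $C_0$, we may assume that $n\ge8E$. Let $H=([n],\chi)$ be grid-free. Take $\Pi$ from Lemma~\ref{lem:partition}, let $m=|\Pi|$, and take $S\in\mathcal S_m$ from Lemma~\ref{lem:cheap}. Then $|S(I)|\le8D$ for every part $I$.

For a part $I$, define vertex sets $X_0(I)\se X_1(I)\se\dots\se X_r(I)$ as follows. Let $X_0(I)=I$. Obtain $X_{j+1}(I)$ from $X_j(I)$ by adding all members of $S(I')$, for every part $I'\se X_j(I)$. Each of these sets is a union of at most $\Delta$ parts, and so has at most $\Delta L$ vertices. For $0\le j<r$, the set
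\[
Y_j(I):=[n]\setminus X_{j+1}(I)
\]
is a union of at most $\Delta+1$ $\Pi$-intervals. None of these is linked to a part $I'\se X_j(I)$, because none contains a member of $S(I')$.

For each part $I$, each $0\le j<r$ and each nonempty $U\se[r]$, consider the matrix
\[
\big(\chi(x,y)\big),\qquad x\in X_j(I)^U,\quad y\in Y_j(I)^{[r]\setminus U}.
\]
Its row indices are covered by at most $\Delta^r$ products of parts. Its column indices are covered by at most $(\Delta+1)^r$ products of the $\Pi$-intervals above. Lemma~\ref{lem:rows} applies to each pair of such products, so the matrix has at most $T'$ distinct rows. Choose one \emph{representative} tuple for each distinct row, and let
\[
\rho_{I,j,U}:X_j(I)^U\to X_j(I)^U
\]
send each tuple to the representative with the same row. Let $R$ be the set of vertices which occur in some representative, over all $I$, $j$ and $U$. Then
\[
|R|\le Em\le n/4+2E\le n/2.
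\]

We record $\Pi$, $S$, $R$, all the maps $\rho_{I,j,U}$, and the induced coloring $H[R]$. There are $2^{O(n)}$ choices for $\Pi$, $S$ and $R$. These determine the sets $X_j(I)$. As those sets have bounded size, there are $O(1)$ choices for each of the $O(n)$ maps. Finally, $H[R]$ is grid-free, so there are at most $h(|R|)$ choices for it.

It remains to show that the record determines $\chi(z)$ for every $z\in[n]^r$. We use induction on the number of entries of $z$ outside $R$. If there are none, then $\chi(z)$ is given by $H[R]$. Otherwise let $z_k\notin R$, and let $I$ be the part containing $z_k$. The $r$ sets $X_{j+1}(I)\setminus X_j(I)$, for $0\le j<r$, are disjoint and do not contain $z_k$. Hence one of them contains no entry of $z$. Fix such a $j$, and put $U=\{i:z_i\in X_j(I)\}$, so that $k\in U$. Write $z=(x,y)$ with $x\in X_j(I)^U$. All entries of $y$ lie in $Y_j(I)$, and therefore
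\[
\chi(z)=\chi\big(\rho_{I,j,U}(x),y\big).
\]
The tuple on the right can be found from the record, and it has fewer entries outside $R$ than $z$. This completes the induction.
\end{proof}

By Lemma~\ref{lem:half} and induction on $n$, we have $h(n)\le C_0^{2n}$. This proves Theorem~\ref{thm:upper}.

\section{Proof of Theorems~\ref{thm:jump} and~\ref{thm:class}}\label{sec:lower}

We first describe the properties $\Q^1,\dots,\Q^s$. Each of them encodes all permutations, using at most $r$ vertices for each entry. For $r=2$, encodings of this kind were extracted by Ramsey arguments in~\cite{TW}.

A \emph{scheme} assigns to every permutation $\pi\in S_m$, for every $m$, a coloring $H_\pi$ together with a list $w^k_a$ of all its vertices. Here $k\in[r]$ and $a\in[m]$, and repetitions are allowed. We require that the order type and the color of
\[
(w^{k_1}_{a_1},\dots,w^{k_r}_{a_r})
\]
are a function, the same for all $m$ and $\pi$, of $(k_1,\dots,k_r)$ and the order types of $(a_1,\dots,a_r)$ and $(\pi(a_1),\dots,\pi(a_r))$. We call this function the \emph{table} of the scheme. It determines each $H_\pi$ up to isomorphism, and there are only finitely many tables.

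An index $k$ is \emph{horizontal} if the comparison of $w^k_a$ with $w^k_{a'}$ depends only on the sign of $a-a'$. In this case the sequence $w^k_1,\dots,w^k_m$ is constant or strictly monotone. The index is \emph{vertical} if the comparison depends only on the sign of $\pi(a)-\pi(a')$. For $U\se[r]$, write $w^U_a=(w^k_a)_{k\in U}$. A scheme is \emph{faithful} if there is a partition $[r]=U\cup W$ such that the following hold for all $\pi$.
\begin{enumerate}
\item[(F1)] All indices in $U$ are horizontal, all indices in $W$ are vertical, and $w^i_1<\dots<w^i_m$ for some $i\in U$.
\item[(F2)] If $a<a'$ and $\pi(a)>\pi(a')$, then $\chi(w^U_a,w^W_{a'})\ne\chi(w^U_a,w^W_a)$.
\end{enumerate}
Each faithful scheme generates a hereditary property, consisting of all induced subcolorings of the $H_\pi$. We let $\Q^1,\dots,\Q^s$ be the properties obtained in this way.

\begin{lemma}\label{lem:faithful}
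If $\Q$ is generated by a faithful scheme, then $|\Q_n|\ge\lfloor n/r\rfloor!$ for all $n$.
\end{lemma}

\begin{proof}
Rename the vertices of $H_\pi$ by setting $u^k_a=w^k_a$ for $k\in U$, and $u^k_b=w^k_{\pi^{-1}(b)}$ for $k\in W$. We claim that the comparison of any two of the vertices $u^k_a$ does not depend on $\pi$.

Let $k$ be horizontal and let $l$ be any index. We show that, for $a\ne a'$, the comparison of $w^k_a$ with $w^l_{a'}$ depends only on the sign of $a-a'$. Take a permutation of length four with positions $a_1<a_2<a_3$ on a prescribed side of $a'$, such that
\[
\pi(a_1),\,\pi(a_3)>\pi(a')>\pi(a_2).
\]
Then $w^k_{a_1}$ and $w^k_{a_3}$ compare with $w^l_{a'}$ in the same way. So does $w^k_{a_2}$, since it lies weakly between them. Hence the sign of $\pi(a)-\pi(a')$ is irrelevant. By symmetry, if one of $k$ and $l$ is vertical, then the sign of $a-a'$ is irrelevant.

This proves the claim for two indices in $U$ and for two indices in $W$. If $k\in U$ and $l\in W$, it shows that $w^k_a$ compares with $w^l_{a'}$ in the same way for all $a\ne a'$. That comparison also holds for $a=a'$, because $w^k_2$ lies weakly between $w^k_1$ and $w^k_3$. The claim follows.

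Now put $m=\lfloor n/r\rfloor$. Given $\sigma\in S_m$, extend it by fixed points to $\pi\in S_n$. The set $\{u^k_a:k\in[r],\,a\in[m]\}$ has at most $n$ vertices. With $i$ as in (F1), add $u^i_{m+1},u^i_{m+2},\dots$ to it until it has exactly $n$ vertices. This is possible because $u^i_1,\dots,u^i_n$ are distinct. The resulting set induces a member $G_\sigma$ of $\Q_n$. By the claim, the position of $u^k_a$ in $G_\sigma$ does not depend on $\sigma$. Hence $G_\sigma$ determines the matrix
\[
M(a,b)=\chi(u^U_a,u^W_b),\qquad a,b\in[m].
\]

Let $\alpha$ be the color $\chi(w^U_a,w^W_{a'})$ in (F2), which depends only on the table. Then $M(a,\sigma(a))\ne\alpha$. On the other hand, if $b<\sigma(a)$ and $b\notin\{\sigma(1),\dots,\sigma(a-1)\}$, then $\sigma^{-1}(b)>a$, and so $M(a,b)=\alpha$. Therefore
\[
\sigma(a)=\min\big\{b\in[m]\setminus\{\sigma(1),\dots,\sigma(a-1)\}:M(a,b)\ne\alpha\big\}.
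\]
Thus $G_\sigma$ determines $\sigma$, and $|\Q_n|\ge m!$.
\end{proof}

\begin{lemma}\label{lem:extract}
Let $\P$ be hereditary, and suppose that for every $K\ge r$ some member of $\P$ has a $K$-grid. Then there is a faithful scheme with $H_\pi\in\P$ for all $\pi$.
\end{lemma}

\begin{proof}
Fix $m\ge2r$. We construct members of $\P$ which satisfy the definition of a faithful scheme for all permutations of length at most $m$. This suffices, since the same table, partition $U\cup W$ and index $i$ will occur for infinitely many $m$.

Let $K$ be large, and take a member of $\P$ with a $K$-grid $I_1,\dots,I_K,J_1,\dots,J_K$. For each $(a,b)$, choose a frame $(v^k_{abc})$, where $k\in[r]$ and $c\in[K]$, and a tied pair $(i,j)$, such that $v^i_{abc}\in I_a$ and $v^j_{abc}\in J_b$ for all $c$. We label each triple $(A,B,C)$ of $r$-subsets of $[K]$. The label records the pair $(i,j)$ chosen for $(\min A,\min B)$. It also records the order types and colors of all $r$-tuples of vertices $v^k_{abc}$ with $(a,b,c)\in A\times B\times C$, where each of $A$, $B$ and $C$ is identified with $[r]$.

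The number of labels depends only on $r$ and $q$. By the product Ramsey theorem~\cite{GRS}, there are three sets of size $rm+r$ such that all triples of $r$-subsets, one from each set, have the same label. Discard the last $r$ elements of each set and renumber the rest. For indices in $[rm]$, the order type and color of
\[
\big(v^{k_1}_{a_1b_1c_1},\dots,v^{k_r}_{a_rb_rc_r}\big)
\]
now depend only on $(k_1,\dots,k_r)$ and the order types of the three tuples $(a_t)$, $(b_t)$ and $(c_t)$. All remaining frames have the same function $\theta$ and the same tied pair $(i,j)$.

For $e\in[r]^r$ and a permutation $\pi$ of length at most $m$, put
\[
w^k_a=v^k_{a,\;\pi(a),\;r(a-1)+e_k},
\]
and let $H_\pi\in\P$ be the coloring induced on these vertices. For fixed $e$, the order type of the third indices of a tuple $(w^{k_1}_{a_1},\dots,w^{k_r}_{a_r})$ is determined by $(k_t)$ and the order type of $(a_t)$. Hence the colorings $H_\pi$ follow a common table.

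For $a<a'$, let $\varepsilon^+_k\in\{<,=,>\}$ be the comparison of $w^k_a$ with $w^k_{a'}$ when $\pi(a)<\pi(a')$, and let $\varepsilon^-_k$ be the comparison when $\pi(a)>\pi(a')$. Neither depends on $e$. If one of them is equality, then so is the other, as the permutations $213$ and $231$ show. So either $\varepsilon_k^+=\varepsilon^-_k$ and $k$ is horizontal, or they are opposite strict inequalities and $k$ is vertical. Let $U$ and $W$ be the sets of indices of the first and the second kind. As $w^i_a\in I_a$ and $w^j_a\in J_{\pi(a)}$, we have $i\in U$ and $j\in W$, and (F1) holds.

Since $i$ and $j$ are tied, $U$ does not split. Hence there are $e,e'\in[r]^r$ which have the same order type on $U$ and the same order type on $W$, but satisfy $\theta(e)\ne\theta(e')$. Let $a<a'$ and $\pi(a)>\pi(a')$. In the tuple $(w^U_a,w^W_{a'})$, every third index on $U$ is smaller than every third index on $W$. Its color $\alpha$ is therefore the same for $e$ and for $e'$. The color of $(w^U_a,w^W_a)$ is $\theta(e)$ in one case and $\theta(e')$ in the other. At least one of these differs from $\alpha$, and that choice satisfies (F2).
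\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:jump} and~\ref{thm:class}]
Clearly $(a)$ implies $(b)$. By Lemma~\ref{lem:faithful}, $(b)$ implies $(c)$. By Lemma~\ref{lem:extract}, $(c)$ implies $(d)$. By Theorem~\ref{thm:upper}, $(d)$ implies $(a)$. Theorem~\ref{thm:jump} is the equivalence of $(a)$ and $(b)$ for the property of being an induced $\F$-free ordered $r$-graph.

For the algorithm, we go through all tables. A table comes from a scheme if and only if, for every permutation, its order types define a linear preorder on the symbols $w^k_a$, and its colors are unchanged when symbols are replaced by equivalent ones. A failure of these conditions, or of (F1) or (F2), involves at most $2r$ positions of the permutation. So the faithful schemes can be listed by examining permutations of length at most $2r$. Furthermore, every $k$-vertex induced subcoloring of some $H_\pi$ already occurs for a permutation of length at most $k$. Given a finite list of forbidden colorings, we can therefore test $(c)$.
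\end{proof}

For Corollary~\ref{cor:nip} we use three results of Braunfeld and Laskowski. By~\cite{BL2}, a hereditary class of relational structures which is not monadically NIP has superexponentially many isomorphism types. By~\cite{BL1}, the following hold in a monadically NIP theory.
\begin{enumerate}
\item[(N1)] Given two mutually indiscernible sequences of tuples and a single element $x$, one of the sequences is indiscernible over $x$.
\item[(N2)] If a sequence of tuples without endpoints is indiscernible over each element of a set $X$, then it is indiscernible over $X$.
\end{enumerate}

\begin{proof}[Proof of Corollary~\ref{cor:nip}]
By~\cite{BL2} and Theorem~\ref{thm:class}, it is enough to show that a monadically NIP property cannot contain the colorings of a faithful scheme. Suppose that it does. Consider the following sequences of points in the plane, indexed by rational $t$:
\[
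A=\{(t,t+10):1<|t|<2\},\quad A'=\{(t+10,t):1<|t|<2\},\quad B=\{(t,-t):|t|<1\}.
\]
Every finite set of these points defines a permutation. By the Ramsey theorem for permutations~\cite{BF} and compactness, some model of the theory contains $r$-tuples $w_p$, for $p\in A\cup A'\cup B$, with two properties. They follow the table of the scheme, and the type of $(w_{p_1},\dots,w_{p_k})$ depends only on the order types of the first and of the second coordinates of the points. Identify $A$, $A'$ and $B$ with the corresponding sequences of tuples, and put $B^W=(w^W_p)_{p\in B}$.

The sequences $A$ and $A'$ are mutually indiscernible. Let $l\in W$ and $p\in B$. If $w^l$ is constant, then $A$ is indiscernible over $w^l_p$. Otherwise $A'$ is not indiscernible over $w^l_p$, since $l$ is vertical and $A'$ has points above and below $p$. So by (N1), $A$ is again indiscernible over $w^l_p$. By (N2), $A$ is indiscernible over $B^W$. As $B$ is indiscernible over $A$, the sequences $A$ and $B^W$ are mutually indiscernible.

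Let $o=(0,0)$ and $k\in U$. Either $w^k$ is constant, or $A$ is not indiscernible over $w^k_o$, since $A$ has points to the left and to the right of $o$. In both cases $B^W$ is indiscernible over $w^k_o$, using (N1) in the second. By (N2), $B^W$ is indiscernible over $w^U_o$. Thus $\chi(w^U_o,w^W_p)$ is the same for all $p\in B$, contradicting (F2).
\end{proof}

\section{Concluding Remarks}

Theorem~\ref{thm:upper} also applies to unordered problems. If there is a $K$ such that every induced $\F$-free $r$-graph has a vertex order without a $K$-grid, then there are only $2^{O(n)}$ such $r$-graphs on $n$ vertices up to isomorphism.

For ordered graphs, the least superexponential speed is exactly $\sum_k\binom n{2k}k!$, see~\cite{TW}. For $r\ge3$, Theorem~\ref{thm:jump} and Lemma~\ref{lem:sharp1} locate the threshold only up to a factor $2^{o(n)}$. It would be interesting to find it exactly, and to describe the values above $1/r$ that $\limsup\log|\P_n|/(n\log n)$ can take.

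Finally, the list in~\cite{BCM} contains both $2^{\Theta(n^2)}$ and $2^{\Theta(n^2\log n)}$. Theorem~\ref{thm:class} explains when a logarithm appears in the exponent at the scale $n$, but our method does not reach the scale $n^{r-1}$ for $r\ge3$. Is there a structural description of the finite families $\F$ with $f(n,\F)\le2^{O(n^{r-1})}$?

\end{document}
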